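\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}

\title[Four-manifolds admitting no four-fold covering]{Four-manifolds admitting no four-fold covering of the sphere branched over an embedded surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\def\Sym{\operatorname{Sym}}
\def\Sign{\operatorname{Sign}}
\def\Fix{\operatorname{Fix}}
\def\Hom{\operatorname{Hom}}
\def\Aut{\operatorname{Aut}}

\begin{document}

\maketitle

\begin{abstract}
Every closed oriented smooth four-manifold is a simple five-fold covering of $S^4$ branched over an embedded surface, by a theorem of Iori and Piergallini.
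We prove that the fifth sheet is necessary, which answers their question.
For a simple four-fold covering by a spin manifold, a signed count of the nodes of the branch surface is congruent to the signature modulo $32$.
In particular the $K3$ surface requires $16$ nodes, and this number is attained.
We construct a four-manifold which is not a covering of degree at most four branched over an embedded surface, even if non-simple coverings are allowed.
By a different method we show that the symmetric square of a genus-$g$ surface requires at least $2g-4$ nodes.
\end{abstract}

\section{Introduction}

A branched covering between four-manifolds is a map which is an ordinary covering away from a surface in the target, called the branch surface.
The covering is simple if the monodromy around this surface exchanges only two sheets.
The branch surface may be disconnected or non-orientable, and its transverse double points, if there are any, are called nodes.

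Coverings with two sheets arise from hyperelliptic fibrations.
Fuller \cite{Fuller} and Siebert--Tian \cite{ST} showed that a hyperelliptic Lefschetz fibration becomes, after blowing up, a double covering of a rational surface branched over an embedded surface.
Hayano and Sato \cite{HS} extended this to hyperelliptic simplified broken Lefschetz fibrations of genus at least $3$.
Since every closed oriented four-manifold carries a simplified broken Lefschetz fibration, they asked how strongly the hyperelliptic condition restricts the total space.
Behind this lies an older problem, which goes back to Montesinos \cite{Mon}: how many sheets are needed to present \emph{every} four-manifold as a covering of a standard one, branched over an embedded surface?

For coverings of $S^4$ the answer has been known to be four or five.
Berstein and Edmonds \cite{BE} showed that $T^4$ needs at least four sheets.
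Piergallini \cite{Pie} proved that every closed connected oriented smooth four-manifold is a simple four-fold covering of $S^4$ branched over a surface with nodes.
Iori and Piergallini \cite{IP} removed the nodes by adding a fifth sheet, and asked whether this sheet is really needed (see also \cite[Problem 4.113]{Kirby}).
Our main result is that it is.

\begin{thm}\label{main1}
The following statements hold.
\begin{enumerate}[(i)]
\item Let $X$ be a closed spin four-manifold, and let $p:X\to S^4$ be a simple covering of degree at most $4$, branched over a nodal surface $B$.
Then one can give each node $x$ of $B$ a sign $\varepsilon(x)=\pm1$ so that
\[
\sum_x\varepsilon(x)\equiv\sigma(X)\pmod{32}.
\]
In particular, if $\sigma(X)\equiv16\pmod{32}$, for example if $X$ is the $K3$ surface, then $B$ has at least $16$ nodes.

\item There is a closed connected oriented smooth four-manifold which admits no covering of $S^4$ of degree at most $4$ branched over an embedded surface, whether simple or not.
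\end{enumerate}
\end{thm}

\begin{rem}
The statement (i) remains true if three-cycles are also allowed as monodromies around $B$ (Theorem \ref{thm:congruence}).
We need this extension to prove (ii).
\end{rem}

Earlier obstructions to branched coverings come from cup products \cite{BE} and from characteristic classes of the tangent bundle \cite{Brand, Viro}.
To prove (i) we instead attach to a spin covering an oriented four-plane bundle over $S^4$.
Its Pontryagin number is $-\sigma(X)/8$, and its Euler number is $1/16$ times the signed number of nodes.
These two numbers satisfy a congruence which is special to rank four.
The bundle is a real analogue of the direct image of a square root of the ramification divisor, which was used by Serre \cite{Serre} and Esnault--Kahn--Viehweg \cite{EKV} for algebraic coverings with odd ramification.
Its characteristic numbers are computed by cutting off a holonomy along $B$, as in Kronheimer--Mrowka \cite{KM}.

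Combining Theorem \ref{main1} with \cite{IP}, we obtain:

\begin{cor}\label{cor:five}
The least $d$ such that every closed connected oriented smooth four-manifold is a covering of $S^4$ of degree at most $d$, branched over an embedded surface, is $5$.
The same holds for simple coverings.
\end{cor}

The bound in (i) is sharp, and the example which shows this is a double covering of $S^2\times S^2$.
The same construction gives hyperelliptic fibrations whose total spaces separate simple from non-simple coverings.

\begin{thm}\label{main3}
The following statements hold.
\begin{enumerate}[(i)]
\item The $K3$ surface is a simple four-fold covering of $S^4$ branched over a surface with exactly $16$ nodes.
\item For each $g\equiv1\pmod4$, there is a genus-$g$ hyperelliptic Lefschetz fibration over $S^2$ whose total space is a four-fold covering of $S^4$ branched over an embedded surface, but is not a simple covering of this kind.
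\end{enumerate}
\end{thm}

The restriction on the singularities of the branch surface is essential in all these statements.
Indeed, by Blair--Cahn--Kjuchukova--Meier \cite{BCKM}, a four-manifold without $1$-handles, such as the $K3$ surface, is a three-fold covering of $S^4$ if the branch surface may have one cone point.

One might expect that spin manifolds are the only exceptions, or that a bounded number of nodes always suffices.
Our last theorem shows that neither is the case.
For a closed connected oriented four-manifold $X$, let $q^+(X)$ and $q^-(X)$ be the positive and negative indices of the symmetric form
\[
Q(x\wedge y,\,z\wedge w)=\langle xyzw,[X]\rangle
\]
on $\Lambda^2H^1(X;\mathbb{R})$.
Put $t(X)=\dim H^1(X;\mathbb{F}_2)-b_1(X)$.

\begin{thm}\label{main2}
If $X$ is a simple four-fold covering of $S^4$ branched over a surface with $\delta$ nodes, then
\[
\frac{\delta}{2}\geq\max\{q^-(X)-b^+(X),\ q^+(X)-b^-(X)\}-t(X).
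\]
In particular, for the non-spin manifold $X=\Sym^2\Sigma_g$ with $g\geq3$, we have $\delta\geq2g-4$.
\end{thm}

The proof uses the cubic resolvent of the covering, which in algebraic geometry underlies the trigonal construction of Recillas \cite{Rec}.
It also uses a transfer computation in the spirit of \cite{BE}.

We do not determine which four-manifolds are four-fold coverings branched over embedded surfaces.
Also, our example in Theorem \ref{main1} (ii) has a non-trivial finite fundamental group, and we do not give a simply connected one.

Section \ref{section:preliminaries} fixes our conventions and computes the signatures of a covering and of its cubic resolvent.
The four-plane bundle is constructed in Section \ref{section:bundle}.
Theorem \ref{main1} is proved in Section \ref{section:four}, Theorem \ref{main2} in Section \ref{section:nonspin}, and Theorem \ref{main3} in Section \ref{section:K3}.

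\section{Preliminaries}\label{section:preliminaries}

\subsection{Branched coverings}

A {\it nodal surface} $B\subset S^4$ is the image of a closed surface under a smooth immersion whose only multiple points are transverse double points.
A {\it component} of $B$ is the image of a connected component of this surface.

The orientation of $S^4$ identifies the orientation system of the normal bundle $\nu$ of the immersion with that of the surface.
Hence each component $C$ has a normal Euler number $e(C)\in\mathbb{Z}$, even if it is non-orientable.
It is the Euler number of $\nu$, and contains no contribution from the nodes.
If $C$ is embedded and orientable, then $e(C)=0$.

\begin{defn}\label{defn:covering}
Let $X$ be a closed oriented smooth four-manifold.
A smooth map $p:X\to S^4$ is a {\it covering of degree $d$ branched over $B$} if it satisfies the following conditions:
\begin{enumerate}
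\item over $S^4\setminus B$, it is an orientation-preserving $d$-sheeted covering and a local diffeomorphism;
\item near each point of $X$, it is written as $(z,w)\mapsto(z,w^m)$ for some $m\geq1$, in suitable complex-valued coordinates.
\end{enumerate}
\end{defn}

The number $m$ is the {\it ramification index} of the point.
The covering is determined by its monodromy $\pi_1(S^4\setminus B)\to\mathfrak{S}_d$, as the completion of an unbranched covering in the sense of Fox \cite{Fox}.
We identify a meridian of $B$ with its image in $\mathfrak{S}_d$, and we discard the components whose meridians are trivial.
By condition (2), the meridians of the two branches at a node have disjoint supports.

\begin{defn}
The covering $p$ is {\it simple} if every meridian is a transposition.
It is {\it almost simple} if every meridian is a transposition or a three-cycle.
\end{defn}

For an almost simple covering, we write $e_2$ (resp.\ $e_3$) for the sum of $e(C)$ over the components whose meridians are transpositions (resp.\ three-cycles).
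If $d=4$, the meridians at a node are two disjoint transpositions.

\begin{rem}
Our condition at the nodes loses no simple coverings.
The two meridians at a node commute, and if they were the same transposition the completion would contain a cone on $\mathbb{RP}^3$.
Moreover, locally flat PL surfaces in $S^4$ can be smoothed, and our obstructions depend only on the homeomorphism type of $X$.
So the non-existence statements apply equally to the PL coverings of \cite{Pie, IP}.
\end{rem}

\subsection{The Galois closure and the cubic resolvent}\label{subsec:resolvent}

Let $p:X\to S^4$ be an almost simple covering of degree $4$, where $X$ may be disconnected.
The orderings of the fibers of $p$ form a principal $\mathfrak{S}_4$-covering of $S^4\setminus B$.
Let $Z$ be its completion.

Over a smooth point of $B$, the map $Z\to S^4$ has the form $(z,w)\mapsto(z,w^m)$ with $m=2$ or $3$.
Over a node it has the form $(z,w)\mapsto(z^2,w^2)$.
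So $Z$ is a closed oriented smooth four-manifold with an orientation-preserving action of $\mathfrak{S}_4$.
Each non-trivial stabilizer is generated by a transposition, by a three-cycle, or by two disjoint transpositions.
The last case occurs exactly over the nodes.

Let $D_4\subset\mathfrak{S}_4$ be the stabilizer of the partition $12|34$.
It has order $8$.
We have
\[
Z/\mathfrak{S}_4=S^4,\qquad Z/\mathfrak{S}_3=X,
\]
and we call $N=Z/D_4$ the {\it cubic resolvent} of $p$.
Over a point of $S^4\setminus B$, the fiber of $N\to S^4$ consists of the three partitions of the fiber of $p$ into two pairs.
The space $N$ is singular over the nodes, but it is a closed oriented rational homology manifold, and $H^*(N;\mathbb{R})=H^*(Z;\mathbb{R})^{D_4}$.

\subsection{Signatures}

The formula for $\sigma(X)$ below is a case of that of Viro \cite{Viro}.
We include a proof which also treats $N$.

\begin{lem}\label{lem:signature}
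We have $\displaystyle\sigma(X)=\sigma(N)=-\frac12e_2-\frac89e_3$.
\end{lem}

\begin{proof}
We use the $G$-signature theorem \cite{AS, Gordon}.
For $g\neq1$, the number $\Sign(g,Z)$ is a sum over the components of $\Fix(g)$.
An isolated point with rotation angles $\theta_1,\theta_2$ contributes $-\cot(\theta_1/2)\cot(\theta_2/2)$.
A surface with normal rotation angle $\theta$ contributes $\csc^2(\theta/2)$ times its normal Euler number.
For involutions this includes non-orientable surfaces.

A four-cycle has no fixed points.
A double transposition has only isolated fixed points, with angles $\pi,\pi$.
So $\Sign(g,Z)=0$ in both cases.

Over a smooth point of $B$ whose meridian is a transposition, $Z$ has $12$ points, and each of the six transpositions fixes two of them.
Hence the fixed surface of a transposition $g$ maps with degree $2$ onto the corresponding components of $B$.
The square of its normal bundle is the pull-back of $\nu$.
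Therefore $\Sign(g,Z)=2\cdot e_2/2=e_2$.

Over a point whose meridian is a three-cycle, $Z$ has $8$ points, and each of the four subgroups of order three fixes two of them.
So for a three-cycle $g$ we get $\Sign(g,Z)=\frac43\cdot2\cdot e_3/3=\frac89e_3$.

For a subgroup $H$ we have $|H|\,\sigma(Z/H)=\sum_{g\in H}\Sign(g,Z)$.
Taking $H=\mathfrak{S}_4$, $\mathfrak{S}_3$ and $D_4$, we obtain
\begin{align*}
0&=\sigma(Z)+6e_2+8\cdot\tfrac89e_3,\\
6\sigma(X)&=\sigma(Z)+3e_2+2\cdot\tfrac89e_3,\\
8\sigma(N)&=\sigma(Z)+2e_2.
\end{align*}
Eliminating $\sigma(Z)$ gives the result.
\end{proof}

\section{A four-plane bundle associated with a spin covering}\label{section:bundle}

In this section, $p:X\to S^4$ is an almost simple covering of degree $4$, and $X$ has a fixed spin structure.
Our aim is the following lemma.

\begin{lem}\label{lem:bundle}
There are an oriented real vector bundle $V\to S^4$ of rank $4$ and a sign $\varepsilon(x)$ for each node $x$ such that
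\[
\langle p_1(V),[S^4]\rangle=\frac1{16}e_2+\frac19e_3,
\qquad
\langle e(V),[S^4]\rangle=\frac1{16}\sum_x\varepsilon(x).
\]
\end{lem}

We first define the bundle away from $B$.
Put $X^\circ=X\setminus p^{-1}(B)$.
This manifold has two spin structures: the restriction of the given one, and the pull-back of the spin structure of $S^4$ by the local diffeomorphism $p$.
Their difference is a class in $H^1(X^\circ;\mathbb{F}_2)$.
Let $\ell\to X^\circ$ be the corresponding flat Euclidean real line bundle, and define a flat Euclidean bundle $(V^\circ,\nabla^\circ)$ of rank $4$ over $S^4\setminus B$ by
\[
V^\circ_y=\bigoplus_{x\in p^{-1}(y)}\ell_x.
\]

\begin{lem}\label{lem:holonomy}
The holonomy of $V^\circ$ around a meridian of $B$ is a rotation through the angle $2\pi\alpha$ in a plane, and is the identity on the orthogonal plane.
Here $\alpha=1/4$ if the meridian is a transposition, and $\alpha=1/3$ if it is a three-cycle.
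At a node, the planes rotated by the two meridians are orthogonal complements of each other.
\end{lem}

\begin{proof}
Take coordinates in which $p(z,w)=(z,w^m)$.
The two spin structures are given by the coordinate framings of the source and of the target.
Along a small circle around $\{w=0\}$, these framings differ by the loop $dp=\operatorname{diag}(1,mw^{m-1})$.
This loop represents $m-1$ in $\pi_1(GL^+_4(\mathbb{R}))=\mathbb{Z}/2$.
So the holonomy of $\ell$ around the circle is $(-1)^{m-1}$.

Consider the summand of $V^\circ$ given by the $m$ sheets which meet at this point.
The holonomy of the meridian acts on it as a signed cyclic permutation $T$ with $T^m=(-1)^{m-1}$.
If $m=1$, then $T$ is the identity.
If $m=2$, then $T^2=-1$, so $T$ is a rotation through $\pi/2$.
If $m=3$, then $T$ is conjugate to the unsigned cyclic permutation, which is a rotation through $2\pi/3$ about an axis.
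At a node the two meridians move disjoint pairs of sheets, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bundle}]
We change $\nabla^\circ$ near $B$ so that it extends over $B$, and then apply Chern--Weil theory.

\vspace{.5em}
\noindent
{\bf Step 1}: {\it Forms near $B$.}
Choose a tubular neighborhood of $B$, given by an immersion of the unit disk bundle of $\nu$.
We may assume that it is injective except near the nodes, where two product pieces $D^2\times D^2$ are identified by exchanging the factors.
Choose a metric connection on $\nu$ which is the product connection on these pieces.

Let $r$ be the radial coordinate, and let $\theta$ be the angular $1$-form of the connection, with integral $1$ over each normal circle.
The form $\theta$ depends on a local orientation of $\nu$, and changes sign with it.
Its differential is pulled back from the surface.
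Let $\beta(r)$ be a smooth function equal to $1$ for $r\leq1/3$ and to $0$ for $r\geq2/3$.
Then
\[
\tau=-d(\beta\theta)
\]
extends smoothly over the zero section, and is a Thom form of $\nu$ with coefficients in the orientation system.
Thus $\tau\wedge\tau$ is an ordinary $4$-form, and its integral over the disk bundle of a component $C$ is $e(C)$.

\vspace{.5em}
\noindent
{\bf Step 2}: {\it The connection.}
Parallel transport in the tubular neighborhood takes a meridian to itself or to its inverse.
So by Lemma \ref{lem:holonomy} there is a parallel orthogonal splitting $V^\circ=P\oplus P'$ on the punctured neighborhood, where $P$ is the plane rotated by the meridian.

Given a local orientation of $\nu$, let $J$ be the orthogonal complex structure on $P$ for which the holonomy of the positive meridian is $\exp(2\pi\alpha J)$.
Since $0<\alpha<1/2$, this determines $J$ uniquely.
We extend $J$ by zero on $P'$.
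It is $\nabla^\circ$-parallel, and it changes sign with the orientation of $\nu$.
Hence $\theta\otimes J$ is well defined even where $B$ is non-orientable, and we can define a metric connection on $V^\circ$ by
\[
\nabla=\nabla^\circ+2\pi\alpha\,\beta\,\theta\otimes J.
\]
Near a node we add one such term for each branch.
The two terms act on orthogonal planes, so they do not interact.
The curvature of $\nabla$ on $P$ is
\begin{equation}\label{eq:curvature}
-2\pi\alpha\,\tau\otimes J.
\end{equation}

\vspace{.5em}
\noindent
{\bf Step 3}: {\it Extension over $B$.}
First consider a smooth point of $B$.
The flat bundle $P'$ has trivial holonomy around the meridian, so it extends as a flat bundle.

In the region $r<1/3$, the holonomy of $(P,\nabla)$ around the meridian is
\[
\exp(-2\pi\alpha J)\exp(2\pi\alpha J)=1.
\]
The curvature there is a multiple of $d\theta$, so its contraction with any vector tangent to a normal disk is zero.
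It follows that the parallel sections along the punctured normal disks form a plane bundle with connection over the surface, and that $(P,\nabla)$ is its pull-back.
So $(P,\nabla)$ also extends.

Near a node we have $V^\circ=P_1\oplus P_2$, where $P_i$ is the plane rotated by the meridian of the $i$-th branch.
By Lemma \ref{lem:holonomy} and the choice of the product connection, $(P_i,\nabla)$ is pulled back from the punctured disk normal to that branch.
It extends over the center of this disk, as above.

We obtain a Euclidean bundle $V\to S^4$ with a smooth metric connection.
It is orientable because $S^4$ is simply connected, and we fix an orientation.

\vspace{.5em}
\noindent
{\bf Step 4}: {\it Characteristic forms.}
By (\ref{eq:curvature}), the plane $P$, oriented locally by $J$, has Euler form $\pm\alpha\tau$ and first Pontryagin form $\alpha^2\tau\wedge\tau$.
The first Pontryagin form is additive under orthogonal sums, and vanishes on flat summands.
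Therefore
\[
\langle p_1(V),[S^4]\rangle=\sum_C\alpha_C^2\,e(C)=\frac1{16}e_2+\frac19e_3.
\]

The Euler form is multiplicative under orthogonal sums.
Outside the pieces $D^2\times D^2$ around the nodes, $V$ locally has a flat summand of rank two, so its Euler form vanishes.
On the piece around a node $x$, the Euler form is $\pm\frac1{16}\tau_1\wedge\tau_2$, where $\tau_1$ and $\tau_2$ are pulled back from the two factors and each has integral $1$ on its factor.
So the integral over this piece is $\varepsilon(x)/16$ for some $\varepsilon(x)=\pm1$.
Summing over the nodes gives the second formula.
\end{proof}

\section{Coverings of degree at most four}\label{section:four}

The following theorem contains the statement (i) in Theorem \ref{main1}.

\begin{thm}\label{thm:congruence}
Let $X$ be a closed spin four-manifold, and let $p:X\to S^4$ be an almost simple covering of degree at most $4$.
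Then there are signs $\varepsilon(x)$ at the nodes such that $\sum_x\varepsilon(x)\equiv\sigma(X)\pmod{32}$.
In particular, if the branch surface is embedded, then $\sigma(X)$ is divisible by $32$.
\end{thm}

\begin{proof}
By adding disjoint copies of $S^4$ to $X$, we may assume that the degree is $4$.
Let $V$ be the bundle of Lemma \ref{lem:bundle}, and write $p_1$ and $e$ for its Pontryagin and Euler numbers.
By Lemmas \ref{lem:signature} and \ref{lem:bundle},
\[
\sigma(X)=-8p_1,\qquad \sum_x\varepsilon(x)=16e.
\]

Oriented four-plane bundles over $S^4$ are classified by $\pi_3(SO(4))\cong\mathbb{Z}^2$, and both $p_1$ and $e$ are homomorphisms on this group.
The group is generated by left and right quaternion multiplication, for which $p_1=\pm2$ and $e=\pm1$ (see \cite{Milnor}).
Hence $p_1\equiv2e\pmod4$ for every such bundle.
It follows that
\[
\sigma(X)=-8p_1\equiv-16e\equiv16e=\sum_x\varepsilon(x)\pmod{32}.\qedhere
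\]
\end{proof}

\begin{proof}[Proof of (i) in Theorem \ref{main1}]
The congruence is a case of Theorem \ref{thm:congruence}.
If $\sigma(X)\equiv16\pmod{32}$, then $|\sum_x\varepsilon(x)|\geq16$, so there are at least $16$ nodes.
The $K3$ surface is spin and has signature $-16$.
\end{proof}

\begin{rem}
For a covering of degree $5$, the same construction gives a bundle of rank $5$.
The Pontryagin number of such a bundle can be any even integer, so only the divisibility of $\sigma(X)$ by $16$ remains.
This is why the fifth sheet removes the obstruction.
\end{rem}

To prove (ii) we must also exclude double transpositions and four-cycles.
The next two lemmas show that they force a condition on the fundamental group.

\begin{lem}\label{lem:factor}
Let $X$ be connected with $H^1(X;\mathbb{F}_2)=0$, and let $p:X\to S^4$ be a covering of degree $4$ branched over an embedded surface $B$.
If $p$ is not almost simple, then it is a composition $X\to Y\to S^4$ of two quotient maps by involutions.
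\end{lem}

\begin{proof}
Let $D$ be a component of $B$ whose meridian is a double transposition or a four-cycle.
Every point over $D$ has even ramification index.
Let $\varphi:\pi_1(S^4\setminus B)\to\mathbb{Z}/2$ be the linking number with $D$ modulo $2$.
It is non-zero on the meridian of $D$, and zero on the meridians of the other components.

A meridian of a component of $p^{-1}(B)$ with ramification index $m$ maps to the $m$-th power of a meridian of $B$.
So $\varphi\circ p_*:\pi_1(X^\circ)\to\mathbb{Z}/2$ vanishes on all these meridians, and factors through $\pi_1(X)$.
By hypothesis it is therefore zero.

Hence $X^\circ\to S^4\setminus B$ factors through the connected double covering $Y^\circ$ defined by $\varphi$.
Both $X^\circ\to Y^\circ$ and $Y^\circ\to S^4\setminus B$ have two sheets, so both are quotient maps by involutions.
These involutions extend to the completions, which gives the required factorization.
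\end{proof}

Let $\Gamma_7=\mathbb{Z}/7\rtimes\mathbb{Z}/3$ and $\Gamma_{13}=\mathbb{Z}/13\rtimes\mathbb{Z}/3$ be the non-abelian groups of orders $21$ and $39$, and put $\Gamma=\Gamma_7\times\Gamma_{13}$.

\begin{lem}\label{lem:group}
There are classes $x_1,x_2\in H^1(\Gamma;\mathbb{F}_3)$ which are fixed by every automorphism of $\Gamma$ and satisfy $x_1x_2\neq0$.
\end{lem}

\begin{proof}
The subgroup $\mathbb{Z}/7$ is the unique Sylow $7$-subgroup of $\Gamma$, so it is characteristic.
Conjugation defines a homomorphism $\Gamma\to\Aut(\mathbb{Z}/7)$ whose image has order three.
Since $\Aut(\mathbb{Z}/7)$ is abelian, this homomorphism is unchanged by composition with any automorphism of $\Gamma$.
It gives an invariant class $x_1\in\Hom(\Gamma,\mathbb{F}_3)$.
In the same way $\mathbb{Z}/13$ gives $x_2$.
These are non-zero classes pulled back from the two factors of $\Gamma$, so $x_1x_2\neq0$ by the K\"unneth formula.
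\end{proof}

\begin{proof}[Proof of (ii) in Theorem \ref{main1}]
Embed a finite $2$-complex with fundamental group $\Gamma$ in $\mathbb{R}^5$, and let $X_\Gamma$ be the boundary of a smooth regular neighborhood.
This is a closed spin four-manifold with fundamental group $\Gamma$ and signature zero.
Put
\[
X=X_\Gamma\,\sharp\,K3.
\]
Then $X$ is spin, $\sigma(X)=-16$ and $\pi_1(X)=\Gamma$.
Since $\Gamma$ has odd order, $H^1(X;\mathbb{F}_2)=0$.

Suppose that $p:X\to S^4$ is a covering of degree at most $4$ branched over an embedded surface.

\vspace{.5em}
\noindent
{\bf Case 1}: {\it $p$ is almost simple.}
This includes all coverings of degree at most $3$.
Theorem \ref{thm:congruence} shows that $32$ divides $\sigma(X)$, which is false.

\vspace{.5em}
\noindent
{\bf Case 2}: {\it $p$ is not almost simple.}
By Lemma \ref{lem:factor}, there are involutions $\iota$ of $X$ and $\kappa$ of $Y=X/\iota$ with $Y/\kappa=S^4$.
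With coefficients in $\mathbb{F}_3$, the cohomology of the quotient by an involution is the invariant part of the cohomology.
So $\kappa$ acts as $-1$ on $H^1(Y;\mathbb{F}_3)$ and on $H^2(Y;\mathbb{F}_3)$.
The product of two classes of degree one on $Y$ is then both invariant and anti-invariant, and hence zero.

Regard $x_1$ and $x_2$ as classes in $H^1(X;\mathbb{F}_3)$.
By Lemma \ref{lem:group} they are fixed by $\iota$, so they are pulled back from $Y$.
Thus $x_1x_2=0$ in $H^2(X;\mathbb{F}_3)$.
But $H^2(\Gamma;\mathbb{F}_3)\to H^2(X;\mathbb{F}_3)$ is injective, because the classifying map of $X$ is $2$-connected.
This contradicts Lemma \ref{lem:group}.
\end{proof}

The same proof applies to every closed spin four-manifold with fundamental group $\Gamma$ and signature congruent to $16$ modulo $32$.

\section{Nodes of coverings by non-spin four-manifolds}\label{section:nonspin}

In this section, $X$ is connected and $p:X\to S^4$ is a simple covering of degree $4$ with $\delta$ nodes.
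Its monodromy group is transitive and generated by transpositions, so it is $\mathfrak{S}_4$.
Hence the spaces $Z$ and $N$ of Subsection \ref{subsec:resolvent} are connected.

We will show that $N$ has nearly the same Betti numbers as $X$, and yet contains the form $Q$ with the opposite sign.

\begin{lem}\label{lem:euler}
We have $\chi(N)=\chi(X)-2+\delta$.
\end{lem}

\begin{proof}
The fibers of $X$ and $N$ have $4$ and $3$ points over $S^4\setminus B$, and $3$ and $2$ points over a smooth point of $B$.
Over a node both have $2$ points, since $(12)$ and $(34)$ act in the same way on the three partitions.
So the difference of the cardinalities is $1$ except at the nodes, where it is $0$.
Counting simplices gives $\chi(X)-\chi(N)=\chi(S^4)-\delta$.
\end{proof}

\begin{lem}\label{lem:b1}
We have $\dim H^1(N;\mathbb{F}_2)\leq\dim H^1(X;\mathbb{F}_2)+1$.
\end{lem}

\begin{proof}
Let $\mathcal{F}$ and $\mathcal{G}$ be the direct images on $S^4$ of the constant sheaves $\mathbb{F}_2$ on $X$ and on $N$.
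The maps are finite, so these sheaves compute the mod $2$ cohomology of $X$ and of $N$.
Let $G_y$ be the local monodromy group at $y\in S^4$.
Up to conjugacy it is $\{1\}$, $\langle(12)\rangle$ or $\langle(12),(34)\rangle$.
The stalk $\mathcal{F}_y$ consists of the $G_y$-invariant $\mathbb{F}_2$-valued functions on the four sheets.
Similarly, $\mathcal{G}_y$ consists of the invariant functions on the three partitions.

Let $\mathcal{K}\subset\mathcal{F}$ and $\mathcal{S}\subset\mathcal{G}$ be the subsheaves of functions whose values sum to zero.
Since $3$ is odd, $\mathcal{G}=\mathbb{F}_2\oplus\mathcal{S}$.
Therefore $H^1(N;\mathbb{F}_2)=H^1(S^4;\mathcal{S})$.

Define $\psi:\mathcal{K}\to\mathcal{S}$ by
\[
\psi(f)(ij|kl)=f(i)+f(j)=f(k)+f(l).
\]
Its kernel consists of the constant functions.
If $G_y$ is trivial, then $\psi$ is onto at $y$ by counting dimensions.
In the other two cases, $\mathcal{S}_y$ has a single non-zero element, and this is the image of the invariant function $(1,1,0,0)$.
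So we have an exact sequence
\[
0\to\mathbb{F}_2\to\mathcal{K}\to\mathcal{S}\to0.
\]
Since $H^2(S^4;\mathbb{F}_2)=0$, the map $H^1(S^4;\mathcal{K})\to H^1(S^4;\mathcal{S})$ is onto.

Finally, summing over the sheets identifies $\mathcal{F}/\mathcal{K}$ with a subsheaf of the constant sheaf $\mathbb{F}_2$.
Its space of global sections has dimension at most $1$.
So the kernel of $H^1(S^4;\mathcal{K})\to H^1(S^4;\mathcal{F})=H^1(X;\mathbb{F}_2)$ has dimension at most $1$, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:reverse}
There is a linear map $\Lambda^2H^1(X;\mathbb{R})\to H^2(N;\mathbb{R})$ under which the intersection form of $N$ pulls back to $-2Q$.
\end{lem}

\begin{proof}
For $i=1,\ldots,4$, let $\pi_i:Z\to X$ be the map which selects the $i$-th point of an ordered fiber.
It has degree $6$.
For $u\in H^k(X;\mathbb{R})$, write $u^{(i)}=\pi_i^*u$.
The sum $\sum_iu^{(i)}$ is $\mathfrak{S}_4$-invariant, so it is pulled back from $S^4$.
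Hence
\begin{equation}\label{eq:trace}
u^{(1)}+u^{(2)}+u^{(3)}+u^{(4)}=0\qquad(k=1,2,3).
\end{equation}

Let $u$ and $v$ have positive degrees adding up to $4$.
Then $\langle u^{(i)}v^{(i)},[Z]\rangle=6\langle uv,[X]\rangle$.
The numbers $\langle u^{(i)}v^{(j)},[Z]\rangle$ with $i\neq j$ are all equal, since $\mathfrak{S}_4$ is transitive on ordered pairs.
By (\ref{eq:trace}) we obtain
\begin{equation}\label{eq:mixed}
\langle u^{(i)}v^{(j)},[Z]\rangle=-2\langle uv,[X]\rangle\qquad(i\neq j).
\end{equation}

For $x\in H^1(X;\mathbb{R})$, put $s(x)=x^{(1)}+x^{(2)}=-x^{(3)}-x^{(4)}$.
An element of $D_4$ either preserves or exchanges the pairs $\{1,2\}$ and $\{3,4\}$, so it acts on all the classes $s(x)$ by the same sign.
Thus $s(x)s(y)$ is $D_4$-invariant, and $x\wedge y\mapsto s(x)s(y)$ defines a map to $H^2(N;\mathbb{R})$.

Put $I=\langle xyzw,[X]\rangle$, and expand $s(x)s(y)s(z)s(w)$ into $16$ terms.
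In two of them all four superscripts agree, and each of these evaluates to $6I$ on $[Z]$.
In each of the other $14$ terms, collect the factors with the same superscript and apply (\ref{eq:mixed}).
The reordering changes the product on $Z$ and the product on $X$ by the same sign, so the term evaluates to $-2I$.
The total is $12I-28I=-16I$.
Since $Z\to N$ has degree $8$, the value on $[N]$ is $-2I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Poincar\'e duality, both $X$ and $N$ satisfy $b^+=\frac12(\chi+\sigma)-1+b_1$.
Lemma \ref{lem:b1} gives $b_1(N)\leq b_1(X)+t(X)+1$.
Together with Lemmas \ref{lem:signature} and \ref{lem:euler}, this yields
\[
b^+(N)\leq b^+(X)+\frac{\delta}{2}+t(X).
\]
On the other hand, Lemma \ref{lem:reverse} gives $b^+(N)\geq q^-(X)$.
Hence $\delta/2\geq q^-(X)-b^+(X)-t(X)$.
The other inequality follows by reversing the orientations of $X$ and $S^4$.

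Now let $X=\Sym^2\Sigma_g$ with $g\geq3$.
We recall its topology from \cite{Mac}.
We have $H_1(X;\mathbb{Z})=\mathbb{Z}^{2g}$, so $t(X)=0$.
The curve $\{\mathrm{pt}\}+\Sigma_g$ has self-intersection $1$, so $X$ is not spin.

The real cohomology of $X$ is the invariant part of that of $\Sigma_g\times\Sigma_g$.
Its degree one part consists of the classes $\hat{x}=x\otimes1+1\otimes x$.
Its degree two part is the direct sum of the line spanned by $\eta=\omega\otimes1+1\otimes\omega$, where $\omega$ is the orientation class of $\Sigma_g$, and the space spanned by the classes $x\otimes y-y\otimes x$.
Since
\[
\hat{x}\hat{y}=\langle xy,[\Sigma_g]\rangle\,\eta+(x\otimes y-y\otimes x),
\]
the cup product maps $\Lambda^2H^1(X;\mathbb{R})$ isomorphically onto a hyperplane of $H^2(X;\mathbb{R})$.
In particular $b_2(X)=g(2g-1)+1$.

The involution exchanging the factors of $\Sigma_g\times\Sigma_g$ fixes the diagonal, which has self-intersection $2-2g$.
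So the $G$-signature theorem gives $\sigma(X)=1-g$.
Thus $b^+(X)=g^2-g+1$ and $b^-(X)=g^2$.
Restricting a form to a hyperplane lowers its negative index by at most one, so $q^-(X)\geq g^2-1$.
We conclude that $\delta\geq2(q^-(X)-b^+(X))\geq2g-4$.
\end{proof}

\section{A simple covering by the $K3$ surface with sixteen nodes}\label{section:K3}

To prove Theorem \ref{main3}, we first construct non-simple coverings, and then perturb them by the following lemma.

\begin{lem}\label{lem:split}
Let $p:X\to S^4$ be a covering of degree $4$ branched over an embedded surface, all of whose meridians are double transpositions.
Then $X$ is also a simple covering of $S^4$ of degree $4$, whose branch surface has $\sum_D|e(D)|$ nodes.
Here $D$ runs over the components of the branch surface of $p$.
\end{lem}

\begin{proof}
Let $U$ be a tubular neighborhood of a component $D$, regarded as the disk bundle of $\nu$.
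Put $R=p^{-1}(D)$, and let $\rho:R\to D$ be the restriction of $p$, which is an unbranched double covering.
The preimage of each normal disk consists of two disks.
So over $U$ the map $p$ factors as
\[
p^{-1}(U)\xrightarrow{\ p'\ }\rho^*U\xrightarrow{\ p''\ }U,
\]
where $p'$ is a double covering branched over the zero section and $p''$ is the unbranched double covering induced by $\rho$.

Let $\lambda$ be the real line bundle over $D$ associated with $\rho$.
The plane bundles $\nu\otimes\lambda$ and $\nu$ have the same orientation system, and their pull-backs to $R$ are isomorphic compatibly with it.
So they have the same Euler number.
As $D$ is connected, $\nu\otimes\lambda$ has a section with exactly $|e(D)|$ zeros, all transverse.
After scaling, we regard it as a small section $s$ of $\rho^*U$ which changes sign under the deck transformation of $\rho$.

Choose a fiber-preserving diffeomorphism $h$ of $\rho^*U$ which is the identity near the boundary and takes the zero section to the graph of $s$.
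Replace $p$ over $U$ by $p''\circ h\circ p'$.
The new branch surface in $U$ is locally the union of the graphs of $s$ and $-s$.
These meet exactly at the zeros of $s$, and transversely there.
Their meridians are disjoint transpositions.
Doing this for every $D$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
For $g\geq1$, let $C\subset\mathbb{CP}^1\times\mathbb{CP}^1$ be a smooth curve of bidegree $(2g+2,4)$.
It is connected.
Let $M_g$ be the double covering branched over $C$.
The smooth curves of this bidegree form a connected family, so the diffeomorphism type of $M_g$ does not depend on $C$.

For generic $C$, one of the two projections induces a genus-$g$ hyperelliptic Lefschetz fibration on $M_g$.
The canonical bundle of $M_g$ is the pull-back of $\mathcal{O}(g-1,0)$, so $M_g$ is spin when $g$ is odd.
Its signature is
\[
\sigma(M_g)=-\tfrac12\,C\cdot C=-8(g+1).
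\]
The manifold $M_1$ is the $K3$ surface.

We now take $C$ to be defined by a small generic real perturbation of
\[
(x_0^2+x_1^2)^{g+1}(y_0^2+y_1^2)^2.
\]
Then $C$ is smooth, is invariant under the complex conjugation $c$, and has no real points.
The involution $c$ is the product of reflections of the two spheres.
Its quotient is the double of $D^2\times D^2$, which is $S^4$, and its fixed torus maps to an embedded torus $T\subset S^4$.
The composition
\[
M_g\longrightarrow\mathbb{CP}^1\times\mathbb{CP}^1\longrightarrow S^4
\]
is a covering of degree $4$ branched over the embedded surface $T\amalg(C/c)$.
Each point of this surface has two preimages, both of ramification index $2$.
So all the meridians are double transpositions.

If $g\equiv1\pmod4$, then $M_g$ is spin and $\sigma(M_g)\equiv16\pmod{32}$.
By Theorem \ref{main1} (i), it is not a simple four-fold covering branched over an embedded surface.
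This proves (ii).

For $g=1$, we have $e(T)=0$ because $T$ is orientable, and $e(C/c)=\frac12\,C\cdot C=16$ because $c$ acts freely near $C$.
Lemma \ref{lem:split} now gives a simple covering by the $K3$ surface with exactly $16$ nodes.
This proves (i).
\end{proof}

\end{document}
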